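\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
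\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\begin{document}

\title{Rigidity theorems for arithmetic coset spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study unitary representations of the \emph{discrete} groups $\bG(\bZ)$ and $\bG(\bQ)$, where $\bG$ is an algebraic group. For large families of subgroups of higher rank, we prove that the projections onto the closed spans of their virtually fixed vectors commute. As a result, \emph{every} unitary representation splits canonically into representations induced from normalizers of algebraic subgroups.

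Using this method, we extend character rigidity from groups to symmetric spaces. For instance, let $\Lambda<\SL_n(\bZ)$ be the stabilizer, up to sign, of a non-degenerate rational quadratic or symplectic form of Witt index at least three. Then every bi-$\Lambda$-invariant positive definite function is a sum of a multiple of the indicator function of $\Lambda$ and of functions on congruence quotients. We also classify the characters of order $d$ of $\PSL_n(\bZ)$ and $\PSL_n(\bQ)$ for $n\geq 2d+2$.

Over fields we obtain new rigid pairs in the sense of Bj\"orklund and Fish. On their coset spaces, the pointwise ergodic theorem holds in $L^1$ along \emph{every} strictly increasing nested sequence of finite sets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General comments}
The theorem of R.~Howe and C.~Moore \cite{HM} says that the matrix coefficients of a unitary representation of $\SL_n(\bR)$ without invariant vectors vanish at infinity. This fails for the discrete groups $\SL_n(\bZ)$ and $\SL_n(\bQ)$, whose irreducible unitary representations cannot be classified in any reasonable sense. One may still hope to understand those representations of a countable group $\Gamma$ which are generated by vectors fixed by a large subgroup $\Lambda$. Equivalently, one may try to describe the bi-$\Lambda$-invariant positive definite functions $\phi$ on $\Gamma$ with $\phi(e)=1$. We call these the \emph{spherical functions} of the pair $(\Gamma,\Lambda)$.

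M.~Bj\"orklund and A.~Fish \cite{BF} call the pair \emph{rigid} if every spherical function is a convex combination of the constant function and the indicator function $1_\Lambda$. They show that on the coset space of a rigid pair, the pointwise ergodic theorem requires no F\o lner condition. Their examples are the affine group of a field with its multiplicative subgroup, and the square $\Gamma_o\times\Gamma_o$ of a character rigid group with its diagonal. The spherical functions of a square are the characters of $\Gamma_o$. These have been classified for many groups of rational points \cite{Ki,PT,Be20} and many lattices of higher rank \cite{Be07,BH,DGGHL}.

A square with its diagonal is only one kind of symmetric pair, and a special one, since the subgroup has a normal complement. The aim of this paper is to prove rigidity for pairs such as $(\SL_n,\SO(q))$, where there is no normal complement and where two conjugates of the subgroup in general position have finite intersection. Our method also gives a structure theorem for arbitrary unitary representations, which we state first.

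\subsection{Continuous vectors}
Throughout the paper, $R$ is a countable integral domain of characteristic zero with field of fractions $k$. The two main cases are $R=\bZ$ and $R=k$. We fix a linear algebraic group $\bG<\GL_N$ with Lie algebra $\fg\subset\mathfrak{gl}_N(k)$, and we set
\[
\Gamma=\bG(k)\cap\GL_N(R).
\]
All algebraic groups, cocharacters and subalgebras are defined over $k$. If $X\in\fg$ is a nilpotent matrix, then $\exp(tX)\in\Gamma$ for all $t$ in some non-zero ideal of $R$.

\begin{definition}[Continuous vectors]
Let $(\cH,\pi)$ be a unitary representation of $\Gamma$ and let $X\in\fg$ be nilpotent. A vector $v$ is \emph{$X$-continuous} if for every $\varepsilon>0$ there is a non-zero ideal $I\subset R$ such that $\exp(IX)\subset\Gamma$ and
\[
\|\pi(\exp tX)v-v\|\leq\varepsilon\quad\textrm{for all $t\in I$}.
\]
For a subalgebra $\fl\subset\fg$, we denote by $\cH[\fl]$ the closed subspace of vectors which are $X$-continuous for every nilpotent $X\in\fl$, and by $Q_\fl$ the orthogonal projection onto it.
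\end{definition}

If $\fl$ is the Lie algebra of $\bL<\bG$, then $\cH[\fl]$ contains all vectors fixed by $\bL\cap\Gamma$. When $R=\bZ$, it also contains those fixed by a subgroup of finite index in $\bL\cap\Gamma$. When $R=k$, a vector is $X$-continuous exactly when it is fixed by $\exp(kX)$.

\subsection{The Algebraicity Theorem}
The subgroups to which our theorem applies are the following.

\begin{definition}[Blocks and stable families]
A \emph{block} is a connected, split, almost simple subgroup $\bH<\bG$ of rank at least two. We identify it with its Lie algebra $\fh$ when convenient.

A family $\cB$ of blocks is \emph{stable} if it is invariant under conjugation by $\Gamma$ and if, for all $\bH,\bH'\in\cB$, each root vector of $\fh'$ is centralized by some non-trivial split torus in $\bH$.

If $\bG$ is split and almost simple, a \emph{long root block} is a $\bG(k)$-conjugate of a subgroup of type $A_2$ generated by long root groups. In the simply laced case all roots count as long.
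\end{definition}

For example, fix $r\geq1$. The copies of $\SL_m$ in $\bG$, with $m\geq2r^2+2$, which act on $k^N$ as a sum of at most $r$ standard or dual modules and a trivial module form a stable family. This is checked in Section \ref{sec:examples}.

\begin{theorem}[Algebraicity Theorem]\label{thm:alg}
Let $\cB$ be a stable family, or the family of all long root blocks in a split almost simple group $\bG$. Let $\cL$ be the countable set of subalgebras of $\fg$ generated by members of $\cB$, including $0$. Then every unitary representation $(\cH,\pi)$ of $\Gamma$ has a unique orthogonal decomposition
\[
\cH=\bigoplus_{\fl\in\cL}\cH_\fl
\quad\textrm{such that}\quad
\cH[\fm]=\bigoplus_{\fl\supset\fm}\cH_\fl\quad\textrm{for all $\fm\in\cL$}.
\]
Moreover, $\pi(g)\cH_\fl=\cH_{\Ad(g)\fl}$ for all $g\in\Gamma$.
\end{theorem}

Thus $\pi$ is a direct sum of representations induced from the normalizers $N_\Gamma(\fl)$. In particular, suppose that $\pi$ is irreducible and has a non-zero vector fixed by $\bH\cap\Gamma$ for some $\bH\in\cB$. Then $\pi$ is induced from a representation of $N_\Gamma(\fl)$, for some $\fl\supset\fh$, in which all vectors are continuous for $\fl$.

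The theorem also gives the identity
\begin{equation}\label{eq:join}
Q_\fl\,Q_\fm=Q_{\langle\fl,\fm\rangle}\quad\textrm{for all $\fl,\fm\in\cL$},
\end{equation}
where $\langle\fl,\fm\rangle$ is the generated subalgebra. For two general subgroups of a group, the projection onto their common fixed vectors is only the limit of alternating projections. Here the limit is reached in one step.

\begin{remark}
Some assumption on the blocks is necessary. Let $\bH$ be the image of $\SL_d$, $d\geq3$, acting on $S^2\bQ^d\oplus\bQ$. By work of J.~Danciger, F.~Gu\'eritaud and F.~Kassel \cite[Section 1.2]{DGK}, the image of $\SL_d(\bZ)$ and a suitable conjugate generate a free product $\Sigma<\SL_N(\bZ)$. The algebra generated by the two blocks contains a nilpotent element outside $\fh$ which commutes with a root vector of $\fh$, and no non-trivial power of its exponential lies in $\Sigma$. Hence \eqref{eq:join} fails in $\ell^2(\SL_N(\bZ)/\Sigma)$.
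\end{remark}

\subsection{Spherical rigidity}
We now turn to symmetric pairs. By a \emph{Chevalley group} we mean a simply connected, split, almost simple group with its standard integral structure.

\begin{theorem}[Spherical Rigidity Theorem]\label{thm:rigid}
Let $\bG$ be a Chevalley group and let $\fm\subsetneq\fg$ be a subalgebra. Suppose that one of the following holds.
\begin{enumerate}[(a)]
\item $\bG=\SL_n$, and $\fm$ is the Lie algebra of a non-degenerate symmetric or alternating form on $k^n$ of Witt index at least three.
\item $\fm$ is a maximal subalgebra and is generated by long root blocks.
\end{enumerate}
Put $\Lambda=N_\Gamma(\fm)$. Then, in every unitary representation $(\cH,\pi)$ of $\Gamma$,
\[
\langle\pi(g)v,w\rangle=\langle\pi(g)Q_\fg v,Q_\fg w\rangle
\quad\textrm{for all $v,w\in\cH[\fm]$ and $g\in\Gamma\setminus\Lambda$}.
\]
\end{theorem}

In case (a), $\Lambda$ is the group of similitudes of the form in $\SL_n(R)$. Case (b) includes the split symmetric pairs $(E_6,F_4)$, $(E_7,A_7)$, $(E_8,D_8)$ and $(F_4,B_4)$. The sub-representation $\cH[\fg]$ is easy to identify, and we obtain a complete list of spherical functions.

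\begin{corollary}[Spherical functions]\label{cor:spherical}
Let $(\Gamma,\Lambda)$ be as in Theorem \ref{thm:rigid}.
\begin{enumerate}[(i)]
\item If $R=k$, then $(\Gamma,\Lambda)$ is a rigid pair.
\item If $R=\bZ$, then every spherical function is a countable convex combination of $1_\Lambda$ and of spherical functions which factor through congruence quotients of $\Gamma$.
\item If $R=\bZ$ and $(\phi_j)$ are spherical functions of pairwise inequivalent finite-dimensional irreducible unitary representations, then $\phi_j\to1_\Lambda$ pointwise.
\end{enumerate}
\end{corollary}

\subsection{Higher order characters}
Bj\"orklund and Fish single out the pairs $(\Gamma_o^d,\Delta)$, where $\Delta$ is the diagonal, and observe that little has been done for $d\geq3$; see \cite[Section 2.2]{BF}. We call their spherical functions \emph{characters of order $d$} of $\Gamma_o$. For a partition $\cP$ of $\{1,\ldots,d\}$, let $\Delta_\cP<\Gamma_o^d$ be the group of tuples which are constant on each class of $\cP$.

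\begin{theorem}[Higher order characters]\label{thm:higher}
Let $\Gamma_o=\PSL_n(R)$, the quotient of $\SL_n(R)$ by its center, and let $n\geq2d+2$.
\begin{enumerate}[(i)]
\item If $R=k$, then the characters of order $d$ are the convex combinations of the functions $1_{\Delta_\cP}$.
\item If $R=\bZ$, then they are the countable convex combinations of spherical functions which vanish outside some $\Delta_\cP$ and factor there through a congruence quotient.
\end{enumerate}
\end{theorem}

For $d=2$, these are theorems of J.~Peterson and A.~Thom \cite{PT} and of B.~Bekka \cite{Be07}, which also hold for smaller $n$.

\subsection{Automatic pointwise ergodic theorems}
As in \cite{BF}, rigidity gives ergodic theorems with no condition on the shape of the averaging sets. For instance, one may average over arbitrary growing families of quadratic forms in a fixed integral equivalence class, taken up to sign.

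\begin{theorem}[Automatic Pointwise Ergodic Theorem]\label{thm:pointwise}
Let $(\Gamma,\Lambda)$ be as in Theorem \ref{thm:rigid} and let $(\Omega,\nu)$ be a probability measure preserving $\Gamma$-space. Suppose that $R=k$ and the action is ergodic, or that $R=\bZ$ and every congruence subgroup acts ergodically. Let $f\in L^1(\Omega,\nu)$ be $\Lambda$-invariant. Then the translates of $f$ indexed by $\Gamma/\Lambda$ are pairwise independent. For every strictly increasing nested sequence $(F_j)$ of finite subsets of $\Gamma/\Lambda$,
\[
\lim_j\frac1{|F_j|}\sum_{s\in F_j}f(s^{-1}x)=\int_\Omega f\,d\nu
\quad\textrm{for $\nu$-almost every $x$}.
\]
\end{theorem}

\subsection{Earlier work and open cases}
For permutation representations $\ell^2(\Gamma/\Sigma)$, our theorems are statements about the subgroups $\Sigma$ which virtually contain a given arithmetic subgroup. Results of this kind are due to T.~N.~Venkataramana \cite{Ve}, and to I.~Chatterji and Venkataramana \cite{CV} in connection with a question of M.~Nori. From this subject we borrow the practice of producing new unipotent elements by commutators. For general representations the difficulty is different: we only know that two fixed spaces are not orthogonal, and we must show that they intersect.

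Two further ideas come from the theory of characters. One is the use of infinitely many orthogonal translates to show that a coefficient vanishes \cite{Be07,PT}. The other is the use of bounded generation to recognize congruence representations \cite{Be07}. The main new step is Proposition \ref{prop:block}. It attaches a Lie algebra to a vector in a way that is canonical enough to be moved around by unipotent elements.

We do not address the part of \cite{BF} which concerns amenable groups, and our method needs unipotent elements, so it says nothing about cocompact lattices. It also misses some symmetric pairs of small rank, such as forms of Witt index two and the pair $(E_6,C_4)$.

\begin{question}
Does Theorem \ref{thm:rigid} hold for every symmetric pair $(\fg,\fm)$ with $\fm$ simple of $k$-rank at least two?
\end{question}

\subsection{Organization of the paper}
In Section \ref{sec:examples} we give examples of stable families and of maximal subalgebras.

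In Section \ref{sec:nil} we prove the analogue of Theorem \ref{thm:alg} for unipotent subalgebras. Section \ref{sec:adm} contains two algebraic lemmas, which are used in Section \ref{sec:block} to decompose the space of continuous vectors of a single block.

In Sections \ref{sec:alg} and \ref{sec:rigid} we prove Theorems \ref{thm:alg} and \ref{thm:rigid}. The remaining statements are deduced in Section \ref{sec:cor}.

\section{Examples of stable families and maximal subalgebras}\label{sec:examples}

We shall use the following observation. Suppose that we are given some vectors in a $k$-vector space $E$ and some linear forms on $E$, at most $c$ in total, and that $\dim E\geq c+2$. The common kernel of the forms contains a plane $E_2$ which meets the span of the vectors trivially. Choose a complement $E_1$ of $E_2$ which contains the vectors. Then $\SL(E_2)$, acting trivially on $E_1$, fixes all the vectors and forms. In particular, a non-trivial split torus of $\SL(E)$ fixes them.

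\subsection{Blocks of small multiplicity}
Let $\cB$ consist of the subgroups $\SL(E)<\bG$, with $\dim E\geq2r^2+2$, for which $k^N$ is a sum of at most $r$ copies of $E$ or $E^*$ and a trivial module. A root vector $X$ of a member of $\cB$ has rank at most $r$, so $X=\sum_{i\leq r}a_i\otimes\xi_i$ with $a_i\in k^N$ and $\xi_i\in(k^N)^*$. With respect to any other member $\SL(E)$, the $a_i$ and $\xi_i$ have at most $2r^2$ components in $E$ or $E^*$. A torus which fixes these components centralizes $X$, so $\cB$ is stable.

The case $r=2$ covers, in large rank, the symmetric subgroups $\GL_m<\operatorname{Sp}_{2m}$ and $\operatorname{Sp}_{2p}\times\operatorname{Sp}_{2q}<\operatorname{Sp}_{2p+2q}$.

\subsection{Diagonal subgroups}\label{subsec:diag}
Let $\bG=\SL_n^d$ with $n\geq2d+2$, and let $\cB$ consist of the $\bG(k)$-conjugates of the diagonal. To check stability we may assume that $\bH$ is the diagonal. A root vector of $\bH'$ is a tuple $(a_i\otimes\xi_i)_{i\leq d}$ of matrices of rank one, and the observation applies with $c=2d$.

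\subsection{Maximal subalgebras}
A simple subalgebra which contains a long root block is spanned by conjugates of that block. Also, $\fm$ is maximal whenever $\fg/\fm$ is an irreducible $\fm$-module. Hence condition (b) of Theorem \ref{thm:rigid} holds for the split pairs
\[
(E_6,F_4),\quad(E_7,A_7),\quad(E_8,D_8),\quad(F_4,B_4),\quad(B_3,G_2).
\]
It also holds for $\fso(q_1)\oplus\fso(q_2)\subset\fso(q_1\perp q_2)$, if $q_1\perp q_2$ is split and both forms have Witt index at least three.

\section{Unipotent subalgebras}\label{sec:nil}

From now on we fix a unitary representation $(\cH,\pi)$ of $\Gamma$. For nilpotent $X\in\fg$, let $Q_X$ be the projection onto the $X$-continuous vectors. The projection of a vector onto the fixed space of a group lies in the closed convex hull of its orbit. Therefore $Q_X$ is the increasing strong limit of the projections onto the $\exp(IX)$-fixed vectors, as the non-zero ideal $I$ decreases. Clearly
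\[
Q_{cX}=Q_X\quad\textrm{and}\quad\pi(g)Q_X\pi(g)^{-1}=Q_{\Ad(g)X}
\quad\textrm{for $c\in k^*$ and $g\in\Gamma$}.
\]

We shall use the spectral theorem in the following form. A countable family $(Q_i)_{i\in J}$ of commuting projections has a joint spectral measure on the set of subsets of $J$. A relation $Q_{i_1}\cdots Q_{i_p}\leq Q_j$ means that almost every subset which contains $i_1,\ldots,i_p$ also contains $j$. If only countably many subsets satisfy all such implications, then the Hilbert space is the direct sum of the corresponding joint eigenspaces.

A subalgebra $\fn\subset\fg$ is \emph{unipotent} if it consists of nilpotent matrices. For a subalgebra $\fa\subset\fn$, we put
\[
\cH^\fn_\fa=\big\{v\in\cH\,:\,Q_Yv=v\textrm{ for $Y\in\fa$, and }Q_Yv=0\textrm{ for $Y\in\fn\setminus\fa$}\big\}.
\]
For fixed $\fn$, these spaces are mutually orthogonal.

\begin{lemma}\label{lem:move}
Let $X\in\fg$ be nilpotent and suppose that $X$ normalizes $\fn$. If $X$ normalizes $\fa$, then $Q_X$ preserves $\cH^\fn_\fa$. Otherwise $Q_X$ vanishes on $\cH^\fn_\fa$.
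\end{lemma}

\begin{proof}
An element $u=\exp(tX)\in\Gamma$ maps $\cH^\fn_\fa$ onto $\cH^\fn_{\Ad(u)\fa}$, which proves the first assertion. If $X$ does not normalize $\fa$, then the stabilizer of $\fa$ in $\exp(kX)$ is a proper algebraic subgroup, and hence trivial. The translates of a vector $v\in\cH^\fn_\fa$ by the infinite group $\exp(IX)$ are then mutually orthogonal. By Bessel's inequality, $v$ is orthogonal to every vector fixed by this group.
\end{proof}

\begin{proposition}[Unipotent splitting]\label{prop:nil}
If $\fn$ is unipotent, then $\cH=\bigoplus_\fa\cH^\fn_\fa$, where $\fa$ ranges over the subalgebras of $\fn$. In particular, the projections $Q_X$ with $X\in\fn$ commute.
\end{proposition}

\begin{proof}
We argue by induction on $\dim\fn$, the case $\dim\fn\leq1$ being trivial. Since $\fn$ has countably many subalgebras, it suffices to show that for $X,X'\in\fn$ the projections $Q_X$ and $Q_{X'}$ commute, and that $Q_XQ_{X'}\leq Q_Y$ for all $Y\in\langle X,X'\rangle$. By induction we may assume that $\fn=\langle X,X'\rangle$.

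The ideal generated by $X$ is then $\fn_1=kX+[\fn,\fn]$, and it has codimension one. By induction and Lemma \ref{lem:move}, the projection $Q_{X'}$ preserves every summand of $\cH=\bigoplus_\fa\cH^{\fn_1}_\fa$, so it commutes with $Q_X$. Furthermore, $Q_XQ_{X'}$ vanishes on a summand unless $\fa$ contains $X$ and is normalized by $X'$, and this forces $\fa=\fn_1$.

Thus a vector $v$ in the range of $Q_XQ_{X'}$ is continuous for $X'$ and for all of $\fn_1$. Choose a Malcev basis $X_1=X',X_2,\ldots,X_d$ of $\fn$ with $X_2,\ldots,X_d\in\fn_1$. For $Y\in\fn$ we have
\[
\exp(tY)=\exp(p_1(t)X_1)\cdots\exp(p_d(t)X_d)\quad\textrm{with $p_i\in t\,k[t]$}.
\]
Given a non-zero ideal $I$, all $p_i(t)$ lie in $I$ when $t$ lies in a sufficiently small non-zero ideal. Hence $v$ is $Y$-continuous.
\end{proof}

\begin{corollary}\label{cor:rules}
Let $\fn$ be unipotent and let $v\in\cH$.
\begin{enumerate}[(i)]
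\item The set $\fn_v$ of all $Y\in\fn$ for which $v$ is $Y$-continuous is a subalgebra.
\item If $X\in\fn$ and $Q_Xv\neq0$, then $Q_Yv\neq0$ for all $Y\in\langle X,\fn_v\rangle$.
\end{enumerate}
\end{corollary}

\begin{proof}
The set $\fn_v$ is the intersection of those $\fa$ for which $v$ has a non-zero component in $\cH^\fn_\fa$. For (ii), the vector $w=Q_Xv$ is continuous for $X$ and $\fn_v$, and hence for $Y$. Therefore $\langle Q_Yv,w\rangle=\langle v,w\rangle\neq0$.
\end{proof}

\section{Admissible subalgebras}\label{sec:adm}

In this section and the next, we fix a block $\bH$, a split maximal torus $\bS<\bH$, and $\fsl_2$-triples $(e_\alpha,h_\alpha,e_{-\alpha})$ for the roots of $\bH$.

If a split torus normalizes a subspace $\fl\subset\fg$, we write $\fl_\chi$ for its weight spaces. For a cocharacter $\lambda$, we write $\fl_{\lambda>0}$ for the sum of the spaces of positive $\lambda$-weight. The subalgebra $\fg_{\lambda>0}$ is always unipotent. By a \emph{weight vector} we mean an element of $\fg_\chi$, where $\chi$ is a \emph{non-zero} character of $\bS$. Two non-zero weights are \emph{opposite} if one is a negative multiple of the other. Vectors whose weights are not opposite lie in a common $\fg_{\lambda>0}$, so Section \ref{sec:nil} applies to them.

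The rank assumption lets us avoid opposite weights. Since the root system of $\bH$ is irreducible of rank at least two, for every $\chi\neq0$ there is a root $\alpha$ which is neither proportional nor orthogonal to $\chi$. For $X\in\fg_\chi$, the Jacobi identity gives
\begin{equation}\label{eq:jacobi}
\chi(h_\alpha)X=[e_\alpha,[e_{-\alpha},X]]-[e_{-\alpha},[e_\alpha,X]],\qquad\chi(h_\alpha)\neq0.
\end{equation}
We call a bracket $[Y,Z]$ \emph{transverse} if $Y$ and $Z$ are homogeneous with linearly independent weights. Neither weight is then proportional to their sum. The two outer brackets in \eqref{eq:jacobi} are transverse.

\begin{definition}[Admissible subalgebra]
A subalgebra $\fl\supset\fh$ of $\fg$ is \emph{admissible} if no proper ideal of $\fl$ contains $\fh$.
\end{definition}

An admissible algebra is perfect. For the weights of any non-trivial split torus of $\bH$, it satisfies
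\begin{equation}\label{eq:gen}
\fl=\sum_{\chi\neq0}\big(\fl_\chi+[\fl_\chi,\fl_{-\chi}]\big),
\end{equation}
since the right hand side is an ideal which meets the simple algebra $\fh$ non-trivially. Conversely, a subalgebra which contains $\fh$ and is generated by weight vectors is admissible.

\begin{lemma}\label{lem:closure}
Let $\fa=\bigoplus_{\chi\neq0}\fa_\chi$ be a graded subspace of $\fg$ which contains every $e_\alpha$. Suppose that $[\fa_\chi,\fa_\psi]\subset\fa$ whenever $\chi$ and $\psi$ are not opposite. Then $\fa$ generates an admissible subalgebra $\fl$ with $\fl_\chi=\fa_\chi$ for all $\chi\neq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:jacobi}, each $\fa_\chi$ is spanned by transverse brackets $[Y,Z]$ with $Y,Z\in\fa$. Let $X'\in\fa_\psi$, where $\psi$ is opposite to $\chi$ and $\chi+\psi\neq0$. In the identity
\[
[[Y,Z],X']=[Y,[Z,X']]-[Z,[Y,X']],
\]
all four brackets on the right are transverse. Hence $[\fa_\chi,\fa_\psi]\subset\fa$ whenever $\chi+\psi\neq0$.

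Now let $D=\ad[X,X']$ with $X\in\fa_\chi$ and $X'\in\fa_{-\chi}$. By the Jacobi identity, $D$ preserves $\fa_\psi$ if $\psi$ is not proportional to $\chi$. The remaining $\fa_\psi$ are spanned by transverse brackets of such spaces, and $D$ is a derivation, so it preserves them too. Thus $\fa+\sum_\chi[\fa_\chi,\fa_{-\chi}]$ is a subalgebra, as required.
\end{proof}

We recall some standard facts about a perfect subalgebra $\fl\subset\fg$; see \cite[Chapter I]{Bou} and \cite[Sections 7 and 21]{Bo}. It has a Levi decomposition $\fl=\fs\oplus\fu$, where $\fs$ may be chosen to contain any given semisimple subalgebra of $\fl$. The algebra $\fs$ is the Lie algebra of a connected semisimple group $\bL<\bG$. The radical $\fu$ acts trivially on the composition factors of the $\fl$-module $k^N$, so $\fn+\fu$ is unipotent for every unipotent $\fn\subset\fl$. By the Jacobson--Morozov Theorem,
\begin{equation}\label{eq:JM}
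\textrm{every nilpotent $X\in\fl$ lies in $\fl_{\mu>0}+\fu$ for some cocharacter $\mu$ of $\bL$}.
\end{equation}

\begin{lemma}\label{lem:saturate}
Let $\fl$ be admissible. If $v$ is $X$-continuous for every weight vector $X\in\fl$, then $v\in\cH[\fl]$.
\end{lemma}

\begin{proof}
Let $\cN$ be the set of nilpotent $X$ for which $v$ is $X$-continuous. We only use Corollary \ref{cor:rules}(i), which says that $\cN$ meets every unipotent subalgebra in a subalgebra. Choose $\fs\supset\fh$ and a maximal split torus $\bT\supset\bS$ of $\bL$. In this proof, weights refer to $\bT$.

We first claim that for $\gamma\neq0$, the space $\fl_\gamma$ is spanned by transverse brackets of elements of $\fl$ and is contained in $\cN$. If $\gamma|_\bS\neq0$, this follows from the hypothesis and from \eqref{eq:jacobi}, upon taking homogeneous components. If $\gamma|_\bS=0$, then \eqref{eq:gen} gives
\begin{equation}\label{eq:zero}
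\fl_\gamma=\sum_{\beta|_\bS\neq0}[\fl_\beta,\fl_{\gamma-\beta}].
\end{equation}
For $\gamma\neq0$ these brackets are transverse, and the claim follows. For $\gamma=0$, formula \eqref{eq:zero} shows that $\fu_0$ is spanned by brackets $[X,Y]$ with $X\in\fl_\beta$, $Y\in\fu_{-\beta}$ and $\beta\neq0$. Since $kX+\fu$ is unipotent, we conclude that $\fu\subset\cN$.

Let $D<\bL(k)$ be the group generated by all $\exp X$ with $X\in\fs_\beta$ and $\beta\neq0$. We next claim that $\Ad(\delta)\fl_\gamma\subset\cN$ for all $\delta\in D$ and $\gamma\neq0$. Suppose that this holds for $\delta$, and let $u=\exp X$ with $X\in\fs_\beta$. If $Y\in\fl_\gamma$ and $\gamma$ is not opposite to $\beta$, then $\Ad(\delta u)Y$ lies in the unipotent algebra generated by $\Ad(\delta)X$ and $\Ad(\delta)Y$, and thus in $\cN$. If $\gamma$ is opposite to $\beta$, then $\fl_\gamma$ is spanned by transverse brackets of vectors of the previous kind. The claim therefore holds for $\delta u$.

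Maximal split tori of $\bL$ are conjugate under $\bL(k)$, and $\bL(k)=D\cdot Z_\bL(\bT)(k)$ by the Bruhat decomposition. Hence every cocharacter $\mu$ of $\bL$ is $D$-conjugate to one of $\bT$. It follows that the unipotent algebra $\fl_{\mu>0}+\fu$ is spanned by elements of $\cN$, so it is contained in $\cN$. We finish by \eqref{eq:JM}.
\end{proof}

\section{The continuous vectors of a block}\label{sec:block}

The aim of this section is to decompose $\cH[\fh]$. No assumption is made here on the position of $\bH$ in $\bG$. For an admissible $\fl$, we define
\[
\cK_\fl=\big\{v\in\cH[\fl]\,:\,v\perp\cH[\fl']\textrm{ for every admissible $\fl'\supsetneq\fl$}\big\}.
\]
This space depends on $\bH$, but not on the choice of $\bS$.

\begin{proposition}[Splitting along a block]\label{prop:block}
We have
\[
\cH[\fh]=\bigoplus_{\fl\textrm{ admissible}}\cK_\fl.
\]
If $\lambda$ is a cocharacter of $\bH$ and $X\in\fg_{\lambda>0}\setminus\fl$, then $Q_X$ vanishes on $\cK_\fl$.
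\end{proposition}

\begin{proof}
\emph{Step 1: If $X$ is a weight vector, then $Q_X$ preserves $\cH[\fh]$.}
Let $\chi$ be the weight of $X$ and let $v\in\cH[\fh]$. By Proposition \ref{prop:nil}, the vector $Q_Xv$ is $e_\beta$-continuous for every root $\beta$ which is not opposite to $\chi$. If $\beta$ is opposite to $\chi$, then \eqref{eq:jacobi} expresses $e_\beta$ through transverse brackets of such root vectors, so $Q_Xv$ is $e_\beta$-continuous as well. By Lemma \ref{lem:saturate}, we have $Q_Xv\in\cH[\fh]$.

\smallskip
\emph{Step 2: These projections commute on $\cH[\fh]$.}
We only need to consider $X$ and $X'$ of opposite weights. Choose $\alpha$ for $X$ as in \eqref{eq:jacobi}, and put $X_\pm=[e_{\pm\alpha},X]$. By \eqref{eq:jacobi} and Corollary \ref{cor:rules}(i), a vector in $\cH[\fh]$ is $X$-continuous if and only if it is continuous for both $X_+$ and $X_-$. The weights of $X_\pm$ are not proportional to that of $X'$, so $Q_{X'}$ commutes with $Q_{X_\pm}$. Hence $Q_{X'}$ preserves the space of $X$-continuous vectors in $\cH[\fh]$, which proves the assertion.

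\smallskip
\emph{Step 3: The decomposition.}
By Corollary \ref{cor:rules}(i), the joint spectral measure of these projections on $\cH[\fh]$ is carried by the sets $\bigcup_\chi\fa_\chi$, with $\fa$ as in Lemma \ref{lem:closure}. By that lemma, $\cH[\fh]=\bigoplus_\fl\cK'_\fl$, where $\fl$ is admissible and where, for each weight vector $X$,
\begin{equation}\label{eq:atom}
Q_X|_{\cK'_\fl}=
\begin{cases}
1&\textrm{if $X\in\fl$},\\
0&\textrm{if $X\notin\fl$}.
\end{cases}
\end{equation}
Lemma \ref{lem:saturate} gives $\cH[\fl]=\bigoplus_{\fl'\supset\fl}\cK'_{\fl'}$, and therefore $\cK'_\fl=\cK_\fl$.

\smallskip
\emph{Step 4: The vanishing.}
Suppose that $v\in\cK_\fl$ and $Q_Xv\neq0$ for some $X\in\fg_{\lambda>0}\setminus\fl$. We choose $\bS$ to contain the image of $\lambda$. After replacing $\lambda$ by a cocharacter in a nearby direction, we may assume that it is regular, so that it defines a system of positive roots.

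Let $\fq$ be an $\bH$-invariant complement of $\fl$ in $\fg$. By Corollary \ref{cor:rules}(ii), the condition $Q_Xv\neq0$ survives if we replace $X$ by its component in $\fq$, or by $[e_\alpha,X]$ with $\alpha>0$. We may thus assume that $X$ is a non-zero element of $\fq_{\lambda>0}$ which commutes with all positive root vectors. Its homogeneous components then have non-zero dominant weights. Among all such $X$ with $Q_Xv\neq0$, we choose one with the fewest components. By \eqref{eq:atom}, it has at least two.

Choose a simple root $\alpha$ such that two of the weights of $X$ take different values at $h_\alpha$. Since the rank is at least two, there is a non-zero dominant cocharacter $\lambda'$ with $\langle\alpha,\lambda'\rangle=0$. Since the root system is irreducible, $\lambda'$ is positive on all non-zero dominant weights. Hence $X$ lies in $\fn=\fg_{\lambda'>0}$.

Both $ke_\alpha+\fn$ and $ke_{-\alpha}+\fn$ are unipotent subalgebras. It follows that $w=Q_Xv$ is continuous for $e_\alpha$ and $e_{-\alpha}$, and that the subspace $\fn_w$ is invariant under $\ad e_{\pm\alpha}$, and hence under $\ad h_\alpha$. So $\fn_w$ contains a non-zero $\ad h_\alpha$-eigencomponent $X'$ of $X$, and
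\[
\langle Q_{X'}v,w\rangle=\langle v,w\rangle\neq0.
\]
But $X'$ has fewer homogeneous components than $X$, which is a contradiction.
\end{proof}

\section{Proof of the Algebraicity Theorem}\label{sec:alg}

Proposition \ref{prop:block} only concerns nilpotent elements which are contracted by a torus of $\bH$. The hypotheses of Theorem \ref{thm:alg} are used to reach the root vectors of other blocks. A \emph{long root element} of a split almost simple $\bG$ is a $\bG(k)$-conjugate of a non-zero vector in a long root space.

\begin{proposition}[Normalizer principle]\label{prop:normal}
Let $\bH$ be a block and let $X\in\fg$ be nilpotent. Suppose that one of the following holds.
\begin{enumerate}[(1)]
\item $X$ is centralized by a non-trivial split torus of $\bH$.
\item $\bH$ is a long root block and $X$ is a long root element.
\end{enumerate}
If $\fl$ is admissible and $Q_X\cK_\fl\neq0$, then $X$ normalizes $\fl$.
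\end{proposition}

We first show how this implies the theorem.

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Let $\fh,\fh'\in\cB$ and let $X$ be a root vector of $\fh'$. We decompose $\cH[\fh]$ as in Proposition \ref{prop:block}. If $X$ does not normalize $\fl$, then $Q_X\cK_\fl=0$. If it does, then $Q_X$ preserves $\cH[\fl]$, so $Q_X\cK_\fl\subset\cH[\fh]$. Thus $Q_X$ commutes with $Q_\fh$. By Lemma \ref{lem:saturate}, the space $\cH[\fh']$ is the intersection of the ranges of these $Q_X$. Hence $Q_\fh$ and $Q_{\fh'}$ commute.

Next we claim that if $\fm$ is generated by $\fh_1,\ldots,\fh_p\in\cB$, then
\begin{equation}\label{eq:meet}
\cH[\fm]=\cH[\fh_1]\cap\cdots\cap\cH[\fh_p].
\end{equation}
Let $v$ belong to the right hand side. Fix $i$ and write $v=\sum v_\fl$, according to Proposition \ref{prop:block} for the block $\fh_i$. If $v_\fl\neq0$ and $X$ is a root vector of some $\fh_j$, then $\langle Q_Xv_\fl,v\rangle=\|v_\fl\|^2\neq0$, so $X$ normalizes $\fl$. Therefore $\fl\cap\fm$ is an ideal of $\fm$, and $\fl$ contains the ideal $\fm_i$ of $\fm$ generated by $\fh_i$. We conclude that $v\in\cH[\fm_i]$ for every $i$.

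The algebra $\fm$ is perfect and equals $\sum\fm_i$. Its radical $\fu$ equals $\sum(\fu\cap\fm_i)$, since the quotient of $\fm$ by the latter is a sum of semisimple ideals. For $\mu$ as in \eqref{eq:JM}, we also have $\fm_{\mu>0}=\sum(\fm_i)_{\mu>0}$. So the unipotent algebra $\fm_{\mu>0}+\fu$ is spanned by nilpotent elements of the $\fm_i$. Corollary \ref{cor:rules}(i) and \eqref{eq:JM} now give $v\in\cH[\fm]$, which proves \eqref{eq:meet}.

Consider the joint spectral measure of the countable family $(Q_\fh)_{\fh\in\cB}$. By \eqref{eq:meet}, it is carried by the sets $\{\fh\in\cB:\fh\subset\fl\}$ with $\fl\in\cL$. Let $\cH_\fl$ be the corresponding joint eigenspaces. Another application of \eqref{eq:meet} gives $\cH[\fm]=\bigoplus_{\fl\supset\fm}\cH_\fl$.

This formula forces $\cH_\fl$ to be the orthogonal complement in $\cH[\fl]$ of the spaces $\cH[\fl']$ with $\fl\subsetneq\fl'\in\cL$. Uniqueness and equivariance follow.
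\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
In case (1), let $\lambda$ be a non-trivial cocharacter of $\bH$ which centralizes $X$, and put $\fn=\fg_{\lambda>0}$. Then $X$ normalizes $\fn$, and Proposition \ref{prop:block} says that $\cK_\fl\subset\cH^\fn_{\fl\cap\fn}$. By Lemma \ref{lem:move}, $X$ normalizes $\fl_{\lambda>0}$. The same holds with $\lambda^{-1}$ in place of $\lambda$, and the two subalgebras generate $\fl$ by \eqref{eq:gen}.

In case (2), we identify $\fh$ with $\fsl(E)$, where $\dim E=3$, and we denote the Killing form of $\fg$ by $\kappa$. Let $Y\in\fsl(E)$ be a nilpotent matrix of rank one. It is a long root element, and a coroot $\lambda$ of $\bH$ associated with it gives a grading $\fg=\fg_{-2}\oplus\cdots\oplus\fg_2$ with $\fg_2=kY$. We claim that
\begin{equation}\label{eq:killing}
\kappa(X,Y)=0\quad\Longrightarrow\quad[Y,X]\in\fl.
\end{equation}
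Indeed, each of the lines $kX$ and $kY$ is normalized by a Borel subgroup, and two Borel subgroups contain a common maximal torus. So $X$ and $Y$ are root vectors for one torus. If $\kappa(X,Y)=0$, then their roots are not opposite, and they generate a unipotent algebra. Corollary \ref{cor:rules}(ii) gives $Q_{[Y,X]}\cK_\fl\neq0$. On the other hand, $\kappa(X,Y)=0$ means that $X$ has no component in $\fg_{-2}$, so $[Y,X]\in\fg_{\lambda>0}$. Proposition \ref{prop:block} now gives \eqref{eq:killing}.

The coroots of $\bH$ only have the weights $0$ and $\pm1$ on $\fg/\fl$. This module is therefore a direct sum of copies of $E$, of $E^*$ and of the trivial module. Suppose that the image of $X$ has a non-zero component $z$ in a copy of $E$, and choose $\xi\in E^*$ with $\xi(z)\neq0$. Since $\ker\xi$ is a plane, it contains some $a\neq0$ with $\kappa(X,a\otimes\xi)=0$. But $(a\otimes\xi)z\neq0$, contrary to \eqref{eq:killing}. Components in $E^*$ are excluded in the same way. We have shown that $[\fh,X]\subset\fl$.

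Finally, let $\delta$ be a product of exponentials of nilpotent elements of $\fl$. Then $\Ad(\delta)$ preserves every ideal of every subalgebra containing $\fl$. Such a subalgebra is thus admissible for $\fh$ if and only if it is admissible for the long root block $\Ad(\delta)\fh$, so the two blocks define the same space $\cK_\fl$. The argument above gives $[\Ad(\delta)\fh,X]\subset\fl$. The span of all $\Ad(\delta)\fh$ is normalized by the nilpotent elements of $\fl$, which generate $\fl$. It is therefore an ideal containing $\fh$, and it equals $\fl$. Hence $[\fl,X]\subset\fl$.
\end{proof}

\section{Proof of the Spherical Rigidity Theorem}\label{sec:rigid}

Let $\cK$ be the orthogonal complement of the sub-representation $\cH[\fg]$ in $\cH[\fm]$. We wish to prove that $\pi(g)\cK\perp\cK$ for all $g\in\Gamma\setminus\Lambda$.

In case (b), both $\fm$ and $\fg$ are generated by long root blocks. Since $\fm$ is maximal, Theorem \ref{thm:alg} gives $\cK=\cH_\fm$, and $\pi(g)\cK=\cH_{\Ad(g)\fm}$ is orthogonal to it.

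We turn to case (a) and denote the form by $(\cdot,\cdot)$. The algebra $\fm$ is simple. It is maximal in $\fg=\fsl_n$ because $\fg/\fm$ is irreducible, and so it equals its own normalizer. For every block $\fh\subset\fm$, both $\fm$ and $\fg$ are admissible, and $\cK=\cK_\fm$.

\begin{lemma}\label{lem:forms}
Let $X\in\fsl_n$ satisfy $X^2=0$ and $Q_X\cK\neq0$. Suppose that $X$ has rank one, or that $X$ has rank two and the form is symmetric. Then $X\in\fm$.
\end{lemma}

The theorem follows from this lemma. Suppose that $\langle\pi(g)v,w\rangle\neq0$ with $v,w\in\cK$. If $Y\in\fm$ is nilpotent and $X=\Ad(g)Y$, then $\pi(g)v$ is $X$-continuous, so $Q_Xw\neq0$. The simple algebra $\fm$ is spanned by its elements of square zero which have rank one (in the alternating case) or rank two (in the symmetric case). The lemma gives $\Ad(g)\fm\subset\fm$, that is, $g\in\Lambda$.

\begin{proof}[Proof of Lemma \ref{lem:forms}]
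We first note that if $W\subset k^n$ has dimension at most two, then $W^\perp$ contains a hyperbolic plane. Indeed, let $U$ be a totally isotropic subspace of dimension three. Then
\[
\dim(U\cap W^\perp)\geq3-\dim W+\dim(U\cap W)>\dim(U\cap W).
\]
So $W^\perp$ contains an isotropic vector outside $W$, and this vector is not orthogonal to all of $W^\perp$.

Suppose that $X=\sum a_i\otimes(b_i,\cdot)$, where all $a_i$ and $b_i$ lie in such a subspace $W$. The split torus of a hyperbolic plane in $W^\perp$ centralizes $X$. By Witt's theorem, this plane lies in a hyperbolic subspace of dimension six, whose special isometry group is a block with $\fh\subset\fm$. By Proposition \ref{prop:normal}, $X$ normalizes $\fm$, so $X\in\fm$. This settles the case of rank one.

Now let the form be symmetric, and let $X$ have rank two and image $A$. If $X$ vanishes on $A^\perp$, then the previous paragraph applies with $W=A$. We show that the other case cannot occur.

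Since $A^\perp$ contains a hyperbolic plane, it is spanned by isotropic vectors. So we could choose an isotropic $e\in A^\perp$ with $Xe\neq0$. Since $n\geq6$, there is a non-zero vector $f\in A^\perp\cap e^\perp\cap\ker X$. The matrix
\[
Y=e\otimes(f,\cdot)-f\otimes(e,\cdot)
\]
lies in $\fm$, satisfies $Y^3=0$ and vanishes on $A$. Hence $X$ and $Y$ lie in the unipotent subalgebra
\[
kY+\big\{Z\,:\,ZA=0\textrm{ and }Z(k^n)\subset A\big\},
\]
and Corollary \ref{cor:rules}(ii) gives $Q_{[X,Y]}\cK\neq0$. But $[X,Y]=Xe\otimes(f,\cdot)$ is nilpotent of rank one, so it lies in $\fm$ by the first case. This is impossible, since the elements of an orthogonal Lie algebra have even rank.
\end{proof}

\section{Spherical functions and pointwise ergodic theorems}\label{sec:cor}

It remains to identify $\cH[\fg]$. We use two known facts about a Chevalley group $\bG$ of rank at least two. First, $\bG(\bZ)$ is a product of finitely many root subgroups $x_\alpha(\bZ)$, repetitions allowed \cite{CK,Ta}. Second, for every $q\geq1$, the normal closure in $\bG(\bZ)$ of all the elements $x_\alpha(q)$ contains a congruence subgroup \cite{BMS,Ma}.

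\begin{lemma}\label{lem:top}
Let $\bG$ be a product of Chevalley groups of rank at least two. If $R=k$, then $\cH[\fg]$ is the space of $\Gamma$-invariant vectors. If $R=\bZ$, then $\cH[\fg]$ is a direct sum of irreducible representations of congruence quotients of $\Gamma$.
\end{lemma}

\begin{proof}
The first assertion holds because $\bG(k)$ is generated by its root subgroups. Let $R=\bZ$ and restrict $\pi$ to $\cH[\fg]$. Each operator $\pi(x_\alpha(1))$ has a basis of eigenvectors whose eigenvalues are roots of unity. Thus $\pi(x_\alpha(\bZ))$ has compact closure in the strong topology of the unitary group. By the first fact, so does $\pi(\Gamma)$. By the Peter--Weyl Theorem, $\pi$ is a direct sum of finite-dimensional irreducible representations. On each of them all $x_\alpha(q)$ act trivially for some $q$, and the second fact applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spherical}]
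Write a spherical function as $\phi(g)=\langle\pi(g)v,v\rangle$, where $v$ is a cyclic $\Lambda$-invariant unit vector. Then $v\in\cH[\fm]$, and $v_1=Q_\fg v$ is also $\Lambda$-invariant. Theorem \ref{thm:rigid} gives
\[
\phi(g)=\|v-v_1\|^2\,1_\Lambda(g)+\langle\pi(g)v_1,v_1\rangle,
\]
so (i) and (ii) follow from Lemma \ref{lem:top}.

For (iii), let $\pi_j$ be the representation associated with $\phi_j$, and let $\phi$ be a pointwise accumulation point of $(\phi_j)$. The representation of $\phi$ is weakly contained in $\bigoplus_{j\geq J}\pi_j$ for every $J$. Since $\Gamma$ has property (T), a finite-dimensional irreducible representation which is weakly contained in a representation is contained in it \cite[Section 1.2]{BHV}. Hence the representation of $\phi$ has no finite-dimensional sub-representation, and $\phi=1_\Lambda$ by (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
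The listed functions are spherical. For the converse, we lift a spherical function $\phi$ to $\Gamma=\SL_n(R)^d$ and write $\phi(g)=\langle\pi(g)v,v\rangle$, with $v$ fixed by the diagonal. We apply Theorem \ref{thm:alg} to the stable family in Subsection \ref{subsec:diag}.

A subalgebra of $\fsl_n\otimes k^d$ which contains the diagonal has the form $\fsl_n\otimes A$, where $A$ is a unital subalgebra of $k^d$. It is therefore the algebra $\fl_\cP$ of tuples which are constant on the classes of some partition $\cP$. Hence $v=\sum v_\cP$ with $v_\cP\in\cH_{\fl_\cP}$, and each $v_\cP$ is fixed by the diagonal.

We have $\Ad(g)\fl_\cP=\fl_{\cP'}$ only if $\cP=\cP'$ and the image of $g$ in $\Gamma_o^d$ lies in $\Delta_\cP$. Thus
\[
\phi(g)=\sum_\cP1_{\Delta_\cP}(g)\,\langle\pi(g)v_\cP,v_\cP\rangle.
\]
Since $v_\cP\in\cH[\fl_\cP]$, we finish by applying Lemma \ref{lem:top} to the product of copies of $\SL_n$ whose Lie algebra is $\fl_\cP$.
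\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}]
Let $\cH=L^2(\Omega,\nu)$. By Lemma \ref{lem:top} and the ergodicity assumption, $\cH[\fg]$ consists of the constant functions. If $A,B\subset\Omega$ are $\Lambda$-invariant measurable sets, then Theorem \ref{thm:rigid} gives
\[
\nu(gA\cap B)=\nu(A)\,\nu(B)\quad\textrm{for all $g\in\Gamma\setminus\Lambda$}.
\]
Hence the functions $x\mapsto f(s^{-1}x)$, for $s\in\Gamma/\Lambda$, are pairwise independent and identically distributed. We enumerate $\bigcup F_j$ so that each $F_j$ is an initial segment. The theorem now follows from the result of N.~Etemadi \cite{Et} that the strong law of large numbers holds for pairwise independent, identically distributed, integrable random variables.
\end{proof}

\end{document}
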